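\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,a4wide,enumitem}
\usepackage[colorlinks=true]{hyperref}
\setlist[enumerate]{wide,label=\emph{(\roman*)}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\ep}{\varepsilon}
\newcommand{\ve}{\vec\varepsilon}
\newcommand{\bc}{\boldsymbol\chi}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Multi-solitons in dimensions four and higher]{On multi-solitons for the energy-critical wave equation in dimensions four and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
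In every dimension $d\ge4$, we prove that the focusing energy-critical wave equation has solutions which split, as $t\to+\infty$, into $K\ge2$ traveling waves with arbitrary distinct speeds and no radiation. For $d\ge7$, the profiles are arbitrary finite-energy stationary solutions. For $d=5,6$, they are arbitrary nondegenerate ones, with no assumption on their decay. For $d=4$, they are ground states whose scales behave like $(\log t)^{-\mu}$, where $\mu$ is an eigenvalue of an explicit matrix built from the relative speeds. The proof develops the energy method of \cite{MM16,Y19,MM25}.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Statement of the main results}
This paper concerns multi-solitons of the equation
\begin{equation}\label{wave}
\partial_t^2u-\Delta u-f(u)=0,\qquad f(u)=|u|^{p-1}u,\qquad p=\frac{d+2}{d-2},
\end{equation}
for real-valued functions on $\R\times\R^d$, $d\ge4$. We write $\vec u=(u,\partial_tu)$. The Cauchy problem is locally well-posed in the energy space $\cE=\dot H^1\times L^2$, whose norm is invariant under the scaling of the equation (see \S\ref{s:cauchy}).

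Let $\Sigma$ be the set of nonzero solutions $Q\in\dot H^1$ of $\Delta Q+f(Q)=0$. It contains the \emph{ground state}
\[
W(x)=\Big(1+\frac{|x|^2}{d(d-2)}\Big)^{-\frac{d-2}2}
\]
and many sign-changing \emph{excited states} \cite{Di,dP}. It is invariant under change of sign and under the conformal group, which includes translations and dilations. Following \cite{DKM}, we call $Q\in\Sigma$ \emph{nondegenerate} if the kernel of $L_Q=-\Delta-f'(Q)$ in $\dot H^1$ is the tangent space to the conformal orbit of $Q$. The ground state is nondegenerate \cite{Re}, and nondegenerate excited states exist \cite{MW}.

For $\ell\in\R^d$ with $|\ell|<1$, and a function $g$, set
\[
\gamma=(1-|\ell|^2)^{-\frac12},\quad T_\ell=(\mathrm{Id}-\ell\otimes\ell)^{-\frac12},\quad g_\ell(x)=g(T_\ell x),\quad \vec g_\ell=(g_\ell,-\ell\cdot\nabla g_\ell).
\]
By Lorentz invariance, each $Q\in\Sigma$ gives a \emph{traveling wave} $\vec u(t)=\vec Q_\ell(\cdot-\ell t)$. Throughout, $K\ge2$, and $\ell_1,\dots,\ell_K$ are distinct vectors with $|\ell_k|<1$ and Lorentz factors $\gamma_k$.

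\begin{theorem}[Multi-solitons in dimension $d\ge5$]\label{th:1}
Let $d\ge5$ and $Q_1,\dots,Q_K\in\Sigma$. If $d\in\{5,6\}$, assume that each $Q_k$ is nondegenerate. Set $\beta=\min(d-3,\frac{d+1}2)$. Then \eqref{wave} has a solution $u$ on some interval $[T_0,+\infty)$ such that
\[
\Big\|\vec u(t)-\sum_{k=1}^K\vec Q_{k,\ell_k}(\cdot-\ell_kt)\Big\|_{\cE}\lesssim t^{1-\beta}.
\]
\end{theorem}

Signs, scales and translations are part of the choice of the $Q_k$, so they are arbitrary. In dimension $4$, the interaction is strong enough to make the scales drift. The ground state of scale $|q|$ and of the sign of $q\neq0$ is
\[
W^q(x)=\frac{8q}{8q^2+|x|^2}.
\]
Define a symmetric $K\times K$ matrix $A$ by
\begin{equation}\label{defA}
A_{kk}=0,\qquad A_{jk}=\frac{2}{\gamma_j^2\gamma_k^2(1-\ell_j\cdot\ell_k)^2-1}>0\quad\text{for }j\ne k.
\end{equation}

\begin{theorem}[Multi-solitons in dimension $4$]\label{th:2}
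Let $d=4$ and $c_1^\infty,\dots,c_K^\infty\in\R^4$. Let $\mu\in\R$ and $q^\infty\in(\R\setminus\{0\})^K$ satisfy $Aq^\infty=\mu q^\infty$. Then \eqref{wave} has a solution $u$ on some interval $[T_0,+\infty)$ such that
\[
\Big\|\vec u(t)-\sum_{k=1}^K\vec W^{\,q_k^\infty(\log t)^{-\mu}}_{\ell_k}(\cdot-\ell_kt-c_k^\infty)\Big\|_{\cE}\lesssim(\log t)^{-\frac14}.
\]
\end{theorem}

By the Perron--Frobenius theorem, the largest eigenvalue of $A$ is positive and has an eigenvector with positive entries. Hence \emph{ground state $K$-solitons exist in dimension $4$ for all distinct speeds}. For $K=2$, we obtain two solitons of the same sign which shrink like $(\log t)^{-A_{12}}$, and two solitons of opposite signs which spread like $(\log t)^{A_{12}}$.

The construction of multi-solitons by backward estimates and compactness goes back to Merle \cite{Me} and Martel \cite{Ma}. C\^ote, Martel and Merle \cite{CMM} added a topological argument for unstable solitons, and C\^ote and Martel \cite{CM} treated excited states of the Klein--Gordon equation. For \eqref{wave} with $d=5$ and ground states, Martel and Merle \cite{MM16} dealt with two solitons and with collinear speeds. Yuan \cite{Y19} allowed non-collinear speeds such that $\sum_i\max_k\ell_{k,i}^2<\frac9{25}$, using the refined approximate solution of \cite{MM18}. Martel and Merle then removed all conditions on the speeds \cite{MM25}, and obtained a classification result \cite{MM26}. Still for $d=5$, Yuan \cite{Y21} treated nondegenerate excited states with additional decay and collinear speeds.

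Theorem~\ref{th:1} contains the existence theorems of \cite{MM16,Y19,MM25,Y21}. In dimension $5$, it removes both the collinearity and the decay assumption of \cite{Y21}. It is anticipated in \cite{MM25}, without proof, that the method of that paper should reach $d\ge6$ and improve the results on excited states. For $d\ge7$, Theorem~\ref{th:1} moreover needs no spectral assumption at all. This is natural in view of soliton resolution, since the sequential decomposition proved in \cite{DJKM} for $3\le d\le5$ allows any element of $\Sigma$ as a profile.

In dimension $4$, Yuan \cite{Y22} built multi-solitons from a special excited state with fast decay, and noted formally that ground states lead to divergent modulation terms. To our knowledge, Theorem~\ref{th:2} gives the first multi-solitons made of ground states with distinct speeds in this dimension. Concentrating multi-bubbles, which form a different regime, are constructed in \cite{JM} for $d=5$ and in \cite{GJZ} for $d=4$. For $d=3$, see Kadar \cite{Ka}. We do not know whether nondegeneracy can be dropped for $d=5,6$, and we do not claim that Theorem~\ref{th:2} describes all ground state multi-solitons for $d=4$.

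\subsection{Outline of the proof}
We solve \eqref{wave} backwards from a large time $S$ and write $\vec u=\vec U+\ve$, where $\vec U$ is a plain sum of modulated solitons and $\ve=(\ep,\eta)$. We modulate along the whole kernel of each $L_{Q_k}$. For a nondegenerate state we use its conformal orbit, as in \cite{DKM}. For $d\ge7$ we use the affine space $Q_k+\ker L_{Q_k}$. Its elements are not stationary, but the interactions are so weak that this defect is negligible.

The error is controlled by a functional $\cH\sim\|\ve\|_\cE^2$ associated with a multiplier $\partial_t+\bc\cdot\nabla+\chi_0$. Between the solitons, the multiplier is proportional to the generator of dilations, and it is slowly deformed into $\partial_t+\ell_k\cdot\nabla$ near the $k$th soliton. This idea is due to Martel and Merle \cite{MM25}, who work with weighted norms. Here we bend the multiplier into that of Morawetz \cite{Mo} before the light cone, along a concave profile. This gives an unweighted estimate
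\[
-\frac{d\cH}{dt}\le\frac\kappa t\,\cH+\text{source terms},\qquad\text{with }\kappa<2,
\]
for all speeds and all $d\ge4$. Theorem~\ref{th:1} follows.

For $d=4$, the error has size $t^{-1}$ up to logarithms, so the strict inequality $\kappa<2$ is essential. Moreover, $\partial_qW^q$ is not in $L^2$, and the scales formally obey $t^2(\log t)\,\ddot q=Aq$. We justify this law through a corrected parameter $w\approx q$, in the spirit of \cite{JL,Ro}. The same parameter allows us to absorb the borderline terms of the energy estimate by integration by parts in time.

\section{Notation and preliminaries}
\subsection{Notation}
The norm of $\cE$ is denoted by $\|\cdot\|$. We set $\la x\ra=(1+|x|^2)^{1/2}$, $F(u)=|u|^{p+1}/(p+1)$, $2_*=\frac{2d}{d+2}$ and $\Delta_\ell=\Delta-(\ell\cdot\nabla)^2$. For pairs $\vec g=(g_1,g_2)$ and $\vec h=(h_1,h_2)$, let
\[
\Omega(\vec g,\vec h)=\int(g_1h_2-g_2h_1),\qquad e_\ell(\vec g)=\tfrac12(|\nabla g_1|^2+g_2^2)+g_2\,\ell\cdot\nabla g_1.
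\]
By Hardy's inequality, for any $x_0$,
\begin{equation}\label{Hardy}
|\Omega(\vec g,\vec h)|\lesssim\big(\|g_1\|_{L^2}+\||x-x_0|g_2\|_{L^2}\big)\|\vec h\|.
\end{equation}
Let $\mathcal X$ be the space of $C^2$ functions with norm $\sum_{i\le2}\sup\la x\ra^{d-2+i}|\nabla^ig|<\infty$.

\subsection{The Cauchy problem}\label{s:cauchy}
For a time interval $I$, set
\[
\|u\|_{\mathcal S(I)}=\|u\|_{L^{\frac{2(d+1)}{d-2}}(I\times\R^d)},\qquad
\|u\|_{\mathcal Y(I)}=\|u\|_{\mathcal S(I)}+\big\||\nabla|^{\frac12}u\big\|_{L^{\frac{2(d+1)}{d-1}}(I\times\R^d)}.
\]
We use the following facts, from \cite{KM} for $d\le5$ and \cite{BC} for $d\ge6$. Data in $\cE$ give a unique maximal solution with $\vec u\in C(I,\cE)$ and $u\in\mathcal Y(I)$ on compact subintervals $I$, and this solution depends continuously on the data. For each $B>0$ there is $\delta>0$ such that, if the data have norm at most $B$ and their free evolution has norm at most $\delta$ in $\mathcal S(I)$, then the solution exists on $I$ and $\|u\|_{\mathcal Y(I)}\le C(B)$.

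For such solutions, $|\nabla|^{1/2}f(u)$ lies in the dual Strichartz space $L^{2(d+1)/(d+3)}_{t,x}$, locally in time. As usual, this justifies the local conservation laws and the multiplier identities below, by mollification in $x$.

\begin{lemma}\label{le:cauchy}
Let $\vec V:[T,+\infty)\to\cE$ be continuous and bounded. There is $\delta_0>0$, depending only on $\sup\|\vec V\|$, with the following properties.
\begin{enumerate}
\item A solution such that $\|\vec u-\vec V\|\le\delta_0$ on a bounded interval extends beyond its endpoints.
\item If $u_n$ are solutions on $[T,S_n]$, with $S_n\to+\infty$ and $\|\vec u_n(t)-\vec V(t)\|\le\delta(t)\le\delta_0$, then there is a solution on $[T,+\infty)$ satisfying the same bound.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $I$ be compact. Since $\vec V(I)$ is compact, the free evolution of a pair within $\delta_0$ of $\vec V(I)$ has norm at most $C\delta_0+o(1)$ in $\mathcal S([-s,s])$, uniformly as $s\to0$. For small $\delta_0$, we get a uniform time of existence and a uniform bound in $\mathcal Y$. This proves (i), and shows in (ii) that $u_n$ is bounded in $\mathcal Y(I)$. By Ascoli's theorem, along a subsequence, $\vec u_n(t)\rightharpoonup\vec u(t)$ for every $t$. By Rellich's theorem, $u$ solves \eqref{wave} in the sense of distributions. As $u\in\mathcal Y(I)$, the Strichartz estimates give $\vec u\in C(I,\cE)$. The bound passes to the weak limit.
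\end{proof}

\subsection{Energy linearization around $Q$}
\begin{lemma}\label{le:family}
Let $Q\in\Sigma$. Then $Q\in\mathcal X$, and $\ker L_Q$ is a subspace of $\mathcal X$ of finite dimension $m$. If $Q$ is nondegenerate or if $d\ge7$, there is a $C^1$ map $a\mapsto Q^a\in\mathcal X$, defined near $0\in\R^m$, such that $Q^0=Q$ and the derivatives $\partial_{a_i}Q^a|_{a=0}$ form a basis of $\ker L_Q$. In the first case $Q^a\in\Sigma$, and in the second case
\begin{equation}\label{defect}
|\Delta Q^a+f(Q^a)|\lesssim|a|^p\la x\ra^{-d-2},\qquad|(\Delta+f'(Q^a))\partial_aQ^a|\lesssim|a|^{p-1}\la x\ra^{-d-2}.
\end{equation}
\end{lemma}
\begin{proof}
Stereographic projection, with the weight $(2/\la x\ra^2)^{(d-2)/2}$, identifies $H^1(\mathbb S^d)$ with $\dot H^1$ and maps $C^2(\mathbb S^d)$ continuously into $\mathcal X$. The function $Q$ corresponds to a weak solution of $-\Delta\tilde Q+\frac{d(d-2)}4\tilde Q=f(\tilde Q)$ on $\mathbb S^d$. Such a solution is bounded \cite{Tr}. It is then $C^3$ by Schauder estimates, because $f'$ is locally H\"older. The kernel of the linearized operator on $\mathbb S^d$ is finite-dimensional and contained in $C^2$.

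Since $\tilde Q\in C^3$, the orbit map from the conformal group to $C^2(\mathbb S^d)$ is $C^1$. In the nondegenerate case, we restrict it to a slice transverse to the stabilizer of $\tilde Q$. If $d\ge7$, we take $Q^a=Q+\sum a_i\psi_i$, where $(\psi_i)$ is a basis of the kernel. Then \eqref{defect} holds because $f'$ is H\"older of exponent $p-1<1$.
\end{proof}

The potential $f'(Q)$ is $O(\la x\ra^{-4})$, so the quadratic form of $L_Q$ on $\dot H^1$ is a compact perturbation of the squared norm. Its negative index $n$ is finite, and $n\ge1$ since the form is negative at $Q$. The operator $L_Q$ on $L^2$ has exactly $n$ negative eigenvalues $-\omega_j^2$, $\omega_j>0$, counted with multiplicity. Let $Y_j$ be corresponding orthonormal eigenfunctions. By standard decay estimates, $Y_j$ and its derivatives up to order two are $O(e^{-\omega|x|})$ for every $\omega<\omega_j$.

\subsection{Energy linearization around $Q_\ell$}
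Let $Q\in\Sigma$ and $|\ell|<1$. Set
\begin{gather*}
H_\ell(\vec g)=\int\big(2e_\ell(\vec g)-f'(Q_\ell)g_1^2\big),\qquad
\cA_\ell\vec g=\big(g_2+\ell\cdot\nabla g_1,\ \Delta g_1+f'(Q_\ell)g_1+\ell\cdot\nabla g_2\big),\\
E_j^\pm(x)=e^{\mp\omega_j\gamma\ell\cdot x}\,Y_j(T_\ell x),\qquad
\vec E_j^\pm=\Big(E_j^\pm,\ \pm\frac{\omega_j}\gamma E_j^\pm-\ell\cdot\nabla E_j^\pm\Big).
\end{gather*}
The pairs $\vec E^\pm_j$ decay exponentially, since $\gamma|\ell\cdot x|\le|\ell||T_\ell x|$. Let $\mathcal K=\{\vec\psi_\ell:\psi\in\ker L_Q\}$. Given a basis $(\psi_i)$ of $\ker L_Q$, fix $\Phi_1,\dots,\Phi_m\in C_c^\infty$ with $\int\Phi_i\psi_{j,\ell}=\delta_{ij}$. For results close to the next lemma, see \cite{CM,Y21}.

\begin{lemma}\label{le:spec}
\begin{enumerate}
\item $\cA_\ell\vec E_j^\pm=\pm\frac{\omega_j}\gamma\vec E_j^\pm$, and $\Omega(\vec E_j^\pm,\cdot)$ vanishes on $\mathcal K$.
\item There is $c>0$ such that, for all $\vec g\in\cE$,
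\[
H_\ell(\vec g)\ge c\|\vec g\|^2-\frac1c\sum_i\Big(\int\Phi_ig_1\Big)^2-\frac1c\sum_{j,\pm}\Omega(\vec E_j^\pm,\vec g)^2.
\]
\item There are $\vec D_1,\dots,\vec D_n\in C_c^\infty\times C_c^\infty$ such that $\int\Phi_iD_{j,1}=0$, $\Omega(\vec E_i^-,\vec D_j)=0$ and $\Omega(\vec E_i^+,\vec D_j)=\delta_{ij}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The function $e^{\pm\omega_jt/\gamma}E_j^\pm(x-\ell t)$ is the Lorentz transform of the solution $e^{\pm\omega_jt}Y_j$ of $(\partial_t^2+L_Q)g=0$. This gives the eigenvalue relation. Also $\cA_\ell=0$ on $\mathcal K$. The symmetric bilinear form of $H_\ell$ is $\Omega(\cA_\ell\vec g,\vec h)$, and
\[
H_\ell(\vec g)=\int\big(|\nabla g_1|^2-(\ell\cdot\nabla g_1)^2-f'(Q_\ell)g_1^2\big)+\int(g_2+\ell\cdot\nabla g_1)^2.
\]
After the change of variables $T_\ell$, we see that $H_\ell$ has negative index $n$ and kernel $\mathcal K$. This completes (i).

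Let $\mathcal V^\pm$ be the span of the $\vec E_j^\pm$. These spaces have dimension $n$, and the sum $\mathcal V^++\mathcal V^-+\mathcal K$ is direct, by the signs of the eigenvalues. The symmetry of the bilinear form gives $(\omega_i+\omega_j)\Omega(\vec E_i^+,\vec E_j^+)=0$. Hence $H_\ell$ vanishes on $\mathcal V^+$, and likewise on $\mathcal V^-$.

Suppose that $H_\ell(\vec g)\le0$ and that all the linear forms in (ii) vanish at $\vec g$. Then $\vec g$ is $H_\ell$-orthogonal to $\mathcal V^\pm$, so $H_\ell\le0$ on $\mathcal V^\pm+\mathcal K+\R\vec g$. A nonpositive subspace has dimension at most $n+m$. Thus $\vec g\in(\mathcal V^++\mathcal K)\cap(\mathcal V^-+\mathcal K)=\mathcal K$, and $\vec g=0$ by the choice of the $\Phi_i$. So $H_\ell$ is positive definite on the common kernel of the linear forms. Since it is a compact perturbation of a coercive form, (ii) follows.

For (iii), it suffices to show that these $m+2n$ linear forms are independent. A relation between them reads $\vec E+(0,\sum s_i\Phi_i)=0$ with $\vec E\in\mathcal V^+\oplus\mathcal V^-$. Pairing with $\mathcal K$ through $\Omega$ gives $s_i=0$, and then $\vec E=0$.
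\end{proof}

\section{Approximate solution of the $K$-soliton problem}
We treat both theorems together up to the end of \S\ref{s:energy}. Let $\vec U^\infty(t)$ be the sum of solitons in the statement under consideration. If $d=4$, we put $Q_k=\operatorname{sign}(q_k^\infty)W$, $\tau=\log t$ and $\varrho=\tau^{-\mu}$. If $d\ge5$, we put $\varrho=1$. The objects of Lemma~\ref{le:spec} associated with $(Q_k,\ell_k)$ carry an index $k$.

\subsection{The approximate solution $\vec U$}
Each soliton depends on a parameter $a_k$. We write $y_k=x-\ell_kt-c_k$ and define
\[
\begin{array}{lllll}
d\ge5:& a_k\in\R^{m_k},& \lambda_k=1,\ c_k=0,& U_k=(Q_k^{a_k})_{\ell_k}(y_k),& U_k^*=Q_{k,\ell_k}(y_k);\\[3pt]
d=4:& a_k=(q_k,c_k),& \lambda_k=|q_k|,& U_k=W^{q_k}_{\ell_k}(y_k),& U_k^*=U_k.
\end{array}
\]
For $d=5,6$, the family $Q^a_k$ is the conformal one. Set
\[
U=\sum_kU_k,\qquad\vec U=\Big(U,-\sum_k\ell_k\cdot\nabla U_k\Big),\qquad R=f(U)+\sum_k\Delta_{\ell_k}U_k.
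\]
We work for $t\ge T_0$ and assume that
\begin{equation}\label{par}
\begin{cases}
|a_k|\le C_0^2\,t^{1-\beta}&\text{if }d\ge5,\\
|q_k-q_k^\infty\varrho|\le\varrho\,\tau^{-\frac14},\quad|c_k-c_k^\infty|\le t^{-\frac14}&\text{if }d=4.
\end{cases}
\end{equation}
The large constant $C_0$ is chosen first, and then $T_0$. Implicit constants depend on neither. The symbol $o(\cdot)$ refers to $t\to+\infty$; it may depend on $C_0$, but is uniform in the solutions and parameters considered. We write $\lesssim_*$ and $O_*$ for bounds which may lose a power of $\log t$ when $d=4$, and which lose nothing when $d\ge5$. Thus
\begin{equation}\label{decay}
|\nabla^iU_k|+|\nabla^i\partial_{a_k}U_k|\lesssim_*\la y_k\ra^{2-d-i},\qquad i\le2.
\end{equation}

\subsection{Main interaction terms}
\begin{lemma}\label{le:int}
Assume \eqref{par}.
\begin{enumerate}
\item If $d\ge5$, then $\|R\|_{L^2}\lesssim t^{-\beta-1}$.
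\item If $d=4$, then $\|R\|_{L^2}\lesssim\varrho t^{-2}$. More precisely,
\[
R=\sum_k3\alpha_kU_k^2+\tilde R,\qquad\alpha_k=4\gamma_k^2t^{-2}(Aq)_k,\qquad\|\tilde R\|_{L^2}\lesssim_*t^{-3}.
\]
\item $\|f'(U)-\sum_kf'(U_k^*)\|_{L^{d/2}}=o(1)$ and $\|(\Delta_{\ell_k}+f'(U))\partial_{a_k}U_k\|_{L^{2_*}}=o(t^{-1})$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $B_k$ be the set where $|x-\ell_kt|\le|x-\ell_jt|$ for all $j$. On $B_k$ we have $|y_j|\gtrsim t+|y_k|$ for $j\ne k$. By \eqref{decay}, on $B_k$,
\begin{align}
\Big|f(U)-\sum_jf(U_j)\Big|&\lesssim_*\la y_k\ra^{-4}(t+|y_k|)^{2-d},\label{pt1}\\
|f'(U)-f'(U_k)|&\lesssim_*\la y_k\ra^{-2}(t+|y_k|)^{-2}.\label{pt2}
\end{align}
For \eqref{pt2}, use that $f'$ is H\"older of exponent $\frac4{d-2}$ if $d\ge6$, and the mean value theorem if $d\le5$.

(i) The right side of \eqref{pt1} is $O(t^{-\beta-1}\la y_k\ra^{\beta-d-1})$, and $d+1-\beta>\frac d2$. The other terms of $R$ are $\Delta_{\ell_k}U_k+f(U_k)$, which vanish for $d\le6$. For $d\ge7$ we have $\beta=\frac{d+1}2$, so
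\[
p(\beta-1)=\frac{(d+2)(d-1)}{2(d-2)}>\frac{d+3}2=\beta+1,
\]
and these terms are $o(t^{-\beta-1})$ in $L^2$ by \eqref{defect}.

(ii) The invariance of the Minkowski norm of $(1,\ell_k)$ gives
\[
|T_{\ell_j}(\ell_k-\ell_j)|^2=\gamma_j^2(1-\ell_j\cdot\ell_k)^2-\gamma_k^{-2}=\frac2{\gamma_k^2A_{jk}}.
\]
Hence $\sum_{j\ne k}U_j=\alpha_k+O_*(t^{-3}\la y_k\ra)$ on $B_k$. Expanding $U^3$, we find $|\tilde R|\lesssim_*t^{-3}\la y_k\ra^{-3}$ on $B_k$. Finally, $\|U_k^2\|_{L^2}\lesssim1$.

(iii) The first bound follows from \eqref{pt2}, and from $a_k=o(1)$ when $d\ge5$. Next, $|f'(U)-f'(U_k)||\partial_{a_k}U_k|\lesssim_*t^{-2}\sum_j\la y_j\ra^{-d}$. This follows from \eqref{pt2} on $B_k$, and from \eqref{decay} on the other $B_j$. Note that $\la x\ra^{-d}\in L^{2_*}$. The remaining term $(\Delta_{\ell_k}+f'(U_k))\partial_{a_k}U_k$ vanishes for $d\le6$. For $d\ge7$ it is $o(t^{-1})$ by \eqref{defect}, because $(p-1)(\beta-1)>2$.
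\end{proof}

\section{Decomposition around the approximate solution}
We will measure the error and its unstable components by
\[
b=C_0t^{-\beta},\quad b_0=t^{-\beta}\quad\text{if }d\ge5;\qquad\quad b=\varrho\,t^{-1}\tau^{-\frac13},\quad b_0=t^{-\frac32}\quad\text{if }d=4.
\]
Fix a smooth function $\vartheta$ with values in $[0,1]$, equal to $1$ near $0$ and supported in the ball of radius $\frac14\min_{j\ne k}|\ell_j-\ell_k|$. Set $\vartheta_k=\vartheta(x/t-\ell_k)$ and
\[
\theta_k\vec g=\big(\lambda_k^{-\frac d2}g_1(y_k/\lambda_k),\ \lambda_k^{-\frac d2-1}g_2(y_k/\lambda_k)\big).
\]

\begin{lemma}[Properties of the decomposition]\label{le:dec}
For $\delta_0$ small and $T_0$ large, let $u$ be a solution with $\|\vec u-\vec U^\infty\|\le\delta_0$ on an interval contained in $[T_0,+\infty)$. There are unique parameters $a_k(t)$, close to those of $\vec U^\infty$ at the scale $\varrho$, such that $\ve=(\ep,\eta)=\vec u-\vec U$ satisfies
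\begin{equation}\label{ortho}
\int\ep\,\Phi_{k,i}(y_k/\lambda_k)=0\qquad\text{for all }k,i.
\end{equation}
They are $C^1$ in $t$ and depend continuously on $u$. Assume moreover \eqref{par} and $\|\ve\|\le b$.
\begin{enumerate}
\item \emph{Equation of $\ve$.} With $M_k=\dot a_k\cdot\partial_{a_k}U_k$ and $G=f(U+\ep)-f(U)$,
\begin{equation}\label{eqe}
\partial_t\ep=\eta-\sum_kM_k,\qquad\partial_t\eta=\Delta\ep+G+R+\sum_k\ell_k\cdot\nabla M_k.
\end{equation}
\item \emph{Parameter estimates.} $|\dot a_k|\lesssim\|\ve\|$.
\item \emph{Unstable directions.} The quantities $z^\pm_{k,j}=\Omega(\vartheta_k\theta_k\vec E^\mp_{k,j},\ve)$ satisfy
\begin{equation}\label{eqz}
\dot z_{k,j}^\pm=\pm\frac{\omega_{k,j}}{\gamma_k\lambda_k}z_{k,j}^\pm+o(b_0/\varrho).
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
\textbf{Step 1.} Decomposition. Rescale the $k$th soliton to unit size. The Jacobian matrix of the conditions \eqref{ortho} with respect to the parameters is then close to a fixed invertible block diagonal matrix, by the choice of the $\Phi_{k,i}$ and by \eqref{decay}. The implicit function theorem applies, uniformly in $t$. The conditions are $C^1$ in $t$ because the $\Phi_{k,i}$ are test functions. The system \eqref{eqe} follows by direct substitution.

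\textbf{Step 2.} Parameters. Differentiating \eqref{ortho} and using \eqref{eqe}, we get
\[
\sum_j\int M_j\,\lambda_k^{-\frac d2}\Phi_{k,i}(y_k/\lambda_k)=O(\|\ve\|)+O(|\dot a_k|\|\ve\|).
\]
The term $j=k$ is a uniformly invertible linear function of $\dot a_k$, and the others are $O_*(t^{-2}|\dot a_j|)$. This gives (ii).

\textbf{Step 3.} Unstable directions. Let $\vec M_j=(M_j,-\ell_j\cdot\nabla M_j)$ and $\cA_k\vec g=(g_2,\Delta g_1+f'(U_k^*)g_1)$. For a time-dependent pair $\vec g$ with compact support, \eqref{eqe} gives
\begin{equation}\label{pair}
\frac d{dt}\Omega(\vec g,\ve)=\Omega(\partial_t\vec g-\cA_k\vec g,\ve)-\sum_j\Omega(\vec g,\vec M_j)+\int g_1\big(R+G-f'(U_k^*)\ep\big).
\end{equation}
Take $\vec g=\vartheta_k\theta_k\vec E_{k,j}^\mp$. By Lemma~\ref{le:spec}(i), the first term on the right is the main term of \eqref{eqz}, up to two errors. The cutoff contributes $O(t^{-2}b)$, by exponential decay, and the variation of $(\lambda_k,c_k)$ contributes $O_*(b^2)$.

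The pairings of $\vec g$ with the $\vec M_i$, $i\ne k$, are $O_*(t^{-2}b)$. By Lemma~\ref{le:spec}(i), its pairing with $\vec M_k$ is $O_*(t^{-2}b)$ if $d=4$, and is $o(b)$ if $d\ge5$, since $a_k=o(1)$. Next, $G_2=G-f'(U)\ep$ satisfies
\begin{equation}\label{G2}
|G_2|\lesssim|\ep|^p+\mathbf 1_{p>2}|U|^{p-2}\ep^2,\qquad\|G_2\|_{L^{2_*}}\lesssim b^{\min(2,p)}.
\end{equation}
By \eqref{pt2}, \eqref{G2} and Lemma~\ref{le:int}, the last integral in \eqref{pair} is $O_*(t^{-2})$ if $d=4$ and $o(b)$ if $d\ge5$. All these errors are $o(b_0/\varrho)$.
\end{proof}

\section{Proof of Theorem~\ref{th:1}}
By Lemma~\ref{le:cauchy}(ii) with $\vec V=\vec U^\infty$, both theorems follow from the next statement.

\begin{proposition}\label{pr:unif}
There is $T_0$ such that, for every $S>T_0$, some solution of \eqref{wave} on $[T_0,S]$ satisfies
\[
\|\vec u(t)-\vec U^\infty(t)\|\le\begin{cases}Ct^{1-\beta}&\text{if }d\ge5,\\ C(\log t)^{-1/4}&\text{if }d=4,\end{cases}
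\]
where $C$ is independent of $S$ and the right side is at most $\delta_0$.
\end{proposition}

\subsection{Bootstrap setting}\label{s:boot}
Let $z^\pm=(z_{k,j}^\pm)_{k,j}$, with the Euclidean norm. For $\xi=(\xi_{k,j})$ in the closed unit ball, let $u$ be the solution with
\begin{equation}\label{data}
\vec u(S)=\vec U(S)+b_0(S)\sum_{k,j}\xi_{k,j}\,\lambda_k\theta_k\vec D_{k,j}.
\end{equation}
Here $a_k(S)=0$ if $d\ge5$. For $d=4$, the values $a_k(S)$ are chosen in Section~\ref{s:four}. By Lemma~\ref{le:spec}(iii), the conditions \eqref{ortho} hold at time $S$, and
\[
z^+(S)=0,\qquad z^-(S)=b_0(S)\xi,\qquad\|\ve(S)\|\lesssim b_0(S).
\]
The bootstrap estimates are
\begin{equation}\label{BS}
\text{\eqref{par}},\qquad\|\ve\|\le b,\qquad|z^+|\le b_0,\qquad|z^-|\le b_0.
\end{equation}
They imply the bound of Proposition~\ref{pr:unif}, and $\|\vec u-\vec U^\infty\|\le\delta_0/2$ for large $T_0$. Let $[T^*,S]$ be the largest subinterval of $[T_0,S]$ ending at $S$ on which $u$ exists and satisfies \eqref{BS}. If $T^*>T_0$, then by Lemma~\ref{le:cauchy}(i) the solution and its decomposition extend slightly below $T^*$, so one of the inequalities is an equality at $T^*$. Since $\lambda_k\approx\varrho$ and $\varrho/t\to0$, \eqref{eqz} shows that, on $[T^*,S]$,
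\begin{equation}\label{trans}
\pm\frac d{dt}\frac{|z^\pm|^2}{b_0^2}>0\qquad\text{whenever }|z^\pm|=b_0.
\end{equation}

\subsection{Energy functional}\label{s:energy}
Fix $\rho$ with $\max_k|\ell_k|<\rho<1$. Let $\phi$ be a smooth concave function on $[0,+\infty)$ such that $\phi(s)=s$ for $s\le\rho$ and $\phi$ is constant for $s\ge1$. Then $0\le\phi'\le1$, $s\phi'\le\phi\le s$ and $\sup\phi<1$. With $r=|x|$, set
\[
\bar\bc=\phi(r/t)\frac xr,\qquad\bar\chi_0=\frac{d-1}{2r}\phi(r/t).
\]
Let $\sigma>0$ be so small that the balls $B(\ell_k,\sigma)$ are disjoint and contained in $B(0,\rho)$. Choose a smooth function $\zeta$ with values in $[0,1]$, supported in $B(0,\sigma)$, equal to $1$ on some ball $B(0,\sigma')$, and such that $|x||\nabla\zeta|+|x|^2|\nabla^2\zeta|\le\sigma$. A slowly varying function of $\log|x|$ will do. Put $\zeta_k=\zeta(x/t-\ell_k)$ and
\[
\bc^k=\zeta_k^2\,\frac{x-\ell_kt}t,\quad\chi_0^k=\zeta_k^2\,\frac{d-1}{2t},\qquad\bc=\bar\bc-\sum_k\bc^k,\quad\chi_0=\bar\chi_0-\sum_k\chi_0^k.
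\]
On the $k$th \emph{core} $\{|x-\ell_kt|\le\sigma't\}$ we have $\bc=\ell_k$ and $\chi_0=0$. Everywhere, for fixed $\sigma$,
\begin{equation}\label{symb}
|\nabla_{t,x}^i\bc|\lesssim(t+|x|)^{-i},\qquad|\nabla_{t,x}^i\chi_0|\lesssim(t+|x|)^{-1-i}.
\end{equation}
With $N=F(U+\ep)-F(U)-f(U)\ep$, we define
\[
\cH=\int\Big\{\frac12(|\nabla\ep|^2+\eta^2)-N+\eta(\bc\cdot\nabla\ep+\chi_0\ep)\Big\}.
\]
We also set $X=\eta+\bc\cdot\nabla\ep+\chi_0\ep$ and, for a function $M$,
\[
\cB_k(M)=\int\Big\{\eta\big((\bc-\ell_k)\cdot\nabla M+\chi_0M\big)-(\ell_k\cdot\nabla M)\big((\bc-\ell_k)\cdot\nabla\ep+\chi_0\ep\big)\Big\}.
\]
The integrand of $\cB_k$ vanishes on the $k$th core.

\begin{lemma}\label{le:H}
There exist $\sigma>0$, $c>0$ and $\kappa\in[1,2)$ such that the following hold under \eqref{BS}.
\begin{enumerate}
\item \emph{Bound and coercivity.} $c\|\ve\|^2-Cb_0^2\le\cH\le C\|\ve\|^2$.
\item \emph{Time variation.}
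\[
\frac{d\cH}{dt}+\frac\kappa t\cH\ge\int RX-\sum_k\cB_k(M_k)-\frac{Cb_0^2}t-o\Big(\frac{b^2}t\Big).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
In Steps 1--3, constants are independent of $\sigma$, and $t$ is large depending on $\sigma$. Let $\cH_0=\cH+\int N$. The derivative of the quadratic form $\cH_0$ along the free wave flow is
\begin{multline*}
\cD[\bc,\chi_0]=\int\Big\{\eta(\partial_t\bc\cdot\nabla\ep+\partial_t\chi_0\,\ep)+\big(\chi_0-\tfrac12\dv\bc\big)(\eta^2-|\nabla\ep|^2)\\
-\sum_{i,j}\partial_i\bc_j\,\partial_i\ep\,\partial_j\ep+\tfrac12\ep^2\Delta\chi_0\Big\}.
\end{multline*}
This expression is linear in $(\bc,\chi_0)$.

\textbf{Step 1.} The radial multiplier. Let $s=r/t$ and
\[
P=\partial_r\ep+\frac{d-1}{2r}\ep,\qquad V=|\nabla\ep|^2-(\partial_r\ep)^2+\frac{(d-1)(d-3)}{4r^2}\ep^2\ge0.
\]
Then
\begin{equation}\label{div}
P^2+V=|\nabla\ep|^2+\frac{d-1}2\dv\Big(\ep^2\frac x{r^2}\Big).
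\end{equation}
So the form $\cH_0$ built with $(\bar\bc,\bar\chi_0)$ in place of $(\bc,\chi_0)$ equals $\int h$, where
\[
h=\tfrac12(\eta^2+P^2+V)+\phi\eta P=(1+\phi)\frac{(\eta+P)^2}4+(1-\phi)\frac{(\eta-P)^2}4+\frac V2.
\]
For a smooth free wave, $\tilde\ep=r^{(d-1)/2}\ep$ satisfies $\partial_r\tilde\ep=r^{(d-1)/2}P$ and
\[
\partial_t^2\tilde\ep=\partial_r^2\tilde\ep+r^{-2}\Big(\Delta_{\mathbb S^{d-1}}-\frac{(d-1)(d-3)}4\Big)\tilde\ep.
\]
We multiply by $\phi(r/t)\partial_r\tilde\ep$ and integrate by parts; there is no boundary term at $r=0$. By density, for all $\ve\in\cE$,
\[
-t\cD[\bar\bc,\bar\chi_0]=\int\tilde h,\qquad
\tilde h=\phi'\,(1+s)\frac{(\eta+P)^2}4+\phi'\,(1-s)\frac{(\eta-P)^2}4+\Big(\frac{2\phi}s-\phi'\Big)\frac V2.
\]
The properties of $\phi$ give $\phi'\,(1\pm s)\le1\pm\phi$. The continuous function $2\phi/s-\phi'$ equals $1$ near $0$ and tends to $0$ at infinity. It is everywhere less than $2$, because $\phi'=1$ wherever $\phi=s$. Its supremum $\kappa_0$ thus lies in $[1,2)$, and
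\begin{equation}\label{hh}
\tilde h\le\kappa_0h\quad\text{on }\R^d,\qquad\tilde h=h\quad\text{for }r\le\rho t.
\end{equation}

\textbf{Step 2.} The cutoffs. Write $\tilde x=x-\ell_kt$. On the support of $\zeta_k$ we have $|\tilde x|\le\sigma t$ and $|\tilde x||\nabla_{t,x}\zeta_k|+|\tilde x|^2|\nabla^2\zeta_k|\lesssim\sigma$. By Hardy's inequality, centered at $0$ and at $\ell_kt$,
\begin{equation}\label{loc}
\int\zeta_k^2\dv\Big(\ep^2\frac x{r^2}\Big)=O(\sigma\|\ve\|^2),\qquad\int\zeta_k^2h=\int\zeta_k^2e_{\ell_k}(\ve)+O(\sigma\|\ve\|^2).
\end{equation}
Moreover,
\[
t\partial_t\bc^k=-\zeta_k^2\ell_k+O(\sigma),\quad t\nabla\bc^k=\zeta_k^2\,\mathrm{Id}+O(\sigma),\quad t|\tilde x||\partial_t\chi_0^k|+t|\tilde x|^2|\Delta\chi_0^k|\lesssim\sigma.
\]
Inserting this in the formula for $\cD$ gives $t\cD[\bc^k,\chi_0^k]=-\int\zeta_k^2e_{\ell_k}(\ve)+O(\sigma\|\ve\|^2)$. Let $\mathcal O=\int(1-\sum_k\zeta_k^2)h$. From \eqref{hh} and \eqref{loc}, we obtain
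\begin{gather}
-t\cD[\bc,\chi_0]=\int\Big(1-\sum_k\zeta_k^2\Big)\tilde h+O(\sigma\|\ve\|^2)\le\kappa_0\mathcal O+C\sigma\|\ve\|^2,\label{D1}\\
\cH_0=\mathcal O+\sum_k\int\zeta_k^2e_{\ell_k}(\ve)+O(\sigma\|\ve\|^2).\notag
\end{gather}
Since $\sup\phi<1$, \eqref{div} and \eqref{loc} also give
\begin{equation}\label{O1}
\mathcal O\ge c\int\Big(1-\sum_k\zeta_k^2\Big)(|\nabla\ep|^2+\eta^2)-C\sigma\|\ve\|^2.
\end{equation}

\textbf{Step 3.} Coercivity. By Lemma~\ref{le:int}(iii) and \eqref{decay},
\[
\int N=\frac12\sum_k\int f'(U_k^*)(\zeta_k\ep)^2+o(1)\|\ve\|^2.
\]
Apply Lemma~\ref{le:spec}(ii) to $\zeta_k\ve$, after translation and rescaling. This pair satisfies \eqref{ortho}, and its pairings with $\theta_k\vec E_{k,j}^\mp$ are $z_{k,j}^\pm+o(1)\|\ve\|$. The terms containing $\nabla\zeta_k$ are $O(\sigma\|\ve\|^2)$ by Hardy's inequality. Hence
\begin{equation}\label{H1}
\cH\ge\mathcal O+c\sum_k\int\zeta_k^2(|\nabla\ep|^2+\eta^2)-C\sigma\|\ve\|^2-Cb_0^2.
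\end{equation}
For small $\sigma$, \eqref{O1} and \eqref{H1} give the lower bound in (i). The upper bound is clear. Then \eqref{D1}, \eqref{H1} and (i) yield
\begin{equation}\label{D2}
-t\cD[\bc,\chi_0]\le(\kappa_0+C_1\sigma)\cH+Cb_0^2
\end{equation}
for some constant $C_1$. We now fix $\sigma$ so that $\kappa=\kappa_0+C_1\sigma<2$.

\textbf{Step 4.} Time variation. By \eqref{eqe},
\[
\frac{d\cH_0}{dt}=\cD[\bc,\chi_0]+\int(G+R)X-\sum_k\Big(\cB_k(M_k)-\int\ep\,\Delta_{\ell_k}M_k\Big).
\]
The partial derivatives of $N$ with respect to $\ep$ and $U$ are $G$ and $G_2$. Therefore
\begin{gather*}
-\frac d{dt}\int N=-\int G\eta+\sum_k\int f'(U)\ep M_k+\sum_k\int G_2\,\ell_k\cdot\nabla U_k,\\
\int G\,\bc\cdot\nabla\ep=-\int N\dv\bc-\int G_2\,\bc\cdot\nabla U.
\end{gather*}
Adding these identities, we get
\[
\frac{d\cH}{dt}=\cD[\bc,\chi_0]+\int RX-\sum_k\cB_k(M_k)+\mathbf h_1+\mathbf h_2+\mathbf h_3,
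\]
where
\begin{gather*}
\mathbf h_1=\int(\chi_0\ep G-N\dv\bc),\qquad\mathbf h_2=\sum_k\int G_2\,(\ell_k-\bc)\cdot\nabla U_k,\\
\mathbf h_3=\sum_k\int\ep\,(\Delta_{\ell_k}+f'(U))M_k.
\end{gather*}
The integrand of $\mathbf h_1$ vanishes on the cores. Outside them, $f'(U)$ is $O_*(t^{-2})$ in $L^{d/2}$. Thus $|\mathbf h_1|\lesssim_*t^{-1}(t^{-2}b^2+b^{p+1})$. Next, $(\ell_k-\bc)\cdot\nabla U_k$ is $O_*(t^{-d/2})$ in $L^{p+1}$, so $|\mathbf h_2|\lesssim_*t^{-d/2}b^{\min(2,p)}$ by \eqref{G2}. This is $o(b^2/t)$, also when $p<2$, since for $d\ge7$
\[
(2-p)\beta=\frac{(d-6)(d+1)}{2(d-2)}<\frac{d-2}2.
\]
Finally, $\mathbf h_3=o(b^2/t)$ by Lemmas~\ref{le:int}(iii) and~\ref{le:dec}(ii). With \eqref{D2}, this proves (ii).
\end{proof}

\subsection{Parameters and energy estimates}
\begin{lemma}\label{le:close}
Let $d\ge5$. For $C_0$ large, and then $T_0$ large, we have $\|\ve\|\le\frac12b$ and $|a_k|\le\frac12C_0^2t^{1-\beta}$ on $[T^*,S]$.
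\end{lemma}
\begin{proof}
Integrating $|\dot a_k|\lesssim b$ from $S$ gives $|a_k|\lesssim C_0t^{1-\beta}$, since $\beta\ge2$. By Lemma~\ref{le:int}(i), $|\int RX|\lesssim C_0t^{-2\beta-1}$. By \eqref{decay} and \eqref{symb},
\[
|\cB_k(M_k)|\lesssim t^{-\frac{d-2}2}b^2=o(b^2/t).
\]
So Lemma~\ref{le:H}(ii) gives $-\frac d{dt}(t^\kappa\cH)\lesssim C_0t^{\kappa-2\beta-1}$. As $\kappa<2\beta$ and $\cH(S)\le CS^{-2\beta}$, we obtain $\cH\le CC_0t^{-2\beta}$. Hence $\|\ve\|^2\lesssim C_0t^{-2\beta}$ by Lemma~\ref{le:H}(i).
\end{proof}

\subsection{End of the proof of Proposition~\ref{pr:unif} for $d\ge5$}\label{s:end}
We use the topological argument of \cite{CMM}. Suppose that $T^*(\xi)>T_0$ for all $|\xi|\le1$. The equality $|z^+|=b_0$ cannot hold at a time in $[T^*,S]$. Indeed, it fails at $S$, and at an earlier time \eqref{trans} would give $|z^+|>b_0$ just afterwards. By Lemma~\ref{le:close}, we must then have $|z^-(T^*)|=b_0(T^*)$.

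By \eqref{trans}, $|z^-|<b_0$ on $(T^*,S]$, and $|z^-|>b_0$ just below $T^*$. Continuous dependence on the data now shows that $T^*$ is a continuous function of $\xi$. Also $T^*=S$ when $|\xi|=1$. Thus $\xi\mapsto z^-(T^*)/b_0(T^*)$ is a continuous retraction of the closed ball onto its boundary, which contradicts Brouwer's theorem. Hence $T^*(\xi)=T_0$ for some $\xi$, and Theorem~\ref{th:1} is proved.

\section{Proof of Theorem~\ref{th:2}}\label{s:four}
It remains to prove Proposition~\ref{pr:unif} for $d=4$. Recall that $\tau=\log t$, $\varrho=\tau^{-\mu}$, $b=\varrho t^{-1}\tau^{-1/3}$ and $b_0=t^{-3/2}$. Under \eqref{BS}, we have $\lambda_k\approx\varrho$ and $|\dot a_k|\lesssim b$.

Fix $\nu\in(\frac14,\frac13)$ such that $\mu+\nu$ is not an eigenvalue of $A$. Write $\R^K=\mathcal F^+\oplus\mathcal F^-$, where $\mathcal F^+$ is spanned by the eigenvectors of $A$ with eigenvalues below $\mu+\nu$, and $\mathcal F^-$ by those with eigenvalues above $\mu+\nu$. The space $\mathcal F^-$ may be trivial. For $\xi'$ in the closed unit ball of $\mathcal F^-$, we take in \eqref{data}
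\[
c_k(S)=c_k^\infty,\qquad q(S)=(\log S)^{-\mu}\big(q^\infty+(\log S)^{-\nu}\xi'\big).
\]

\subsection{The equation of the scales}
Define
\begin{gather*}
Z_k=\partial_{q_k}U_k=\frac{8(|T_{\ell_k}y_k|^2-8q_k^2)}{(8q_k^2+|T_{\ell_k}y_k|^2)^2},\qquad Z_k^\sharp=(t-\gamma_k^2\,\ell_k\cdot y_k)Z_k,\\
\vec Z_k^\sharp=(Z_k^\sharp,\ Z_k-\ell_k\cdot\nabla Z_k^\sharp),\qquad J_k=\Omega(\vartheta_k\vec Z_k^\sharp,\ve).
\end{gather*}
For constant parameters, $Z_k^\sharp$ is a multiple of the Lorentz transform of the solution $t\,\partial_qW^q$ of the linearized equation, translated in space. Hence $(\partial_t-\cA_k)\vec Z_k^\sharp=0$ in that case. Since $\int_{\R^4}(W^q)^3=-\int\Delta W^q=32\pi^2q$, and since $\partial_qW^q\sim8|x|^{-2}$ at infinity, we have
\begin{equation}\label{const}
3\int U_k^2Z_k=\frac{32\pi^2}{\gamma_k},\qquad\int\vartheta_kZ_k^2=\frac{128\pi^2}{\gamma_k}\,\tau+O(\log\tau).
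\end{equation}

\begin{lemma}\label{le:J}
Under \eqref{BS}, we have $|J_k|\lesssim t\tau^{1/2}\|\ve\|$ and
\[
\dot J_k=128\pi^2\gamma_k\big(\tau\dot q_k+t^{-1}(Aq)_k\big)+O(b\log\tau).
\]
\end{lemma}
\begin{proof}
We drop the index $k$, except in $U_k$. On the support of $\vartheta_k$, for $i=0,1$,
\[
|\nabla^iZ^\sharp|\lesssim t(\lambda+|y|)^{-2-i},\qquad|\nabla^i\partial_aZ^\sharp|\lesssim t(\lambda+|y|)^{-3-i},
\]
and the second component of $\vec Z^\sharp$ obeys the same bounds as $\nabla Z^\sharp$. The bound on $J$ follows from \eqref{Hardy}. We now estimate the three terms of \eqref{pair} with $\vec g=\vartheta_k\vec Z^\sharp$.

\emph{First term.} The derivatives of $\vartheta_k$ produce a pair of size $(O(t^{-2}),O(t^{-3}))$, supported where $|y|\approx t$. By \eqref{Hardy}, it contributes $O(b)$. The variation of the parameters contributes $O(|\dot a|\,t\lambda^{-1}b)=O(b)$.

\emph{Second term.} For $j\ne k$, we have $|\nabla^iM_j|\lesssim bt^{-2-i}$ on the support of $\vartheta_k$, so $\Omega(\vec g,\vec M_j)=O(b)$. For $j=k$, using $1+\gamma^2|\ell|^2=\gamma^2$, we find
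\[
-\Omega(\vec g,\vec M)=\int\vartheta_k\Big\{\gamma^2ZM+(t-\gamma^2\ell\cdot y)\big(Z\,\ell\cdot\nabla M-M\,\ell\cdot\nabla Z\big)\Big\}.
\]
Here $M=\dot qZ+\tilde M$ with $\tilde M=-\dot c\cdot\nabla U_k$. By \eqref{const}, the part $\dot qZ$ gives $128\pi^2\gamma\tau\dot q+O(b\log\tau)$. As $|\nabla^i\tilde M|\lesssim b\lambda(\lambda+|y|)^{-3-i}$, the terms in $\tilde M$ without the factor $t$ are $O(b)$. In the term with the factor $t$, removing the cutoff costs $O(b\lambda/t)$, and what is left is $-2t\int\tilde M\,\ell\cdot\nabla Z$. By radial symmetry, this is a multiple of $\int\nabla W^q\cdot\nabla\partial_qW^q$. It vanishes, since $\|\nabla W^q\|_{L^2}$ is independent of $q$.

\emph{Third term.} By Lemma~\ref{le:int}(ii) and \eqref{const},
\[
\int\vartheta_kZ^\sharp R=\frac{32\pi^2}\gamma\,t\alpha_k+O_*(t^{-2})=128\pi^2\gamma\,t^{-1}(Aq)_k+O_*(t^{-2}).
\]
Finally, $G-3U_k^2\ep=G_2+3(U^2-U_k^2)\ep$. Since $\|\vartheta_kZ^\sharp\|_{L^4}\lesssim t/\lambda$, the first part contributes $O(tb^2/\lambda)=O(b)$. By \eqref{pt2}, the second part contributes $O_*(b/t)$.
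\end{proof}

We introduce the corrected scales
\[
w_k(t)=q_k(t)-\frac1{128\pi^2\gamma_k}\Big(\frac{J_k(t)}{\log t}-\frac{J_k(S)}{\log S}\Big).
\]
Then $w(S)=q(S)$ and $|J_k(S)|/\log S\lesssim S^{-1/2}$. Lemma~\ref{le:J} gives
\begin{equation}\label{eqw}
|w-q|\lesssim\varrho\,\tau^{-\frac56},\qquad\dot w=-\frac{Aw}{t\tau}+O\Big(\frac{\varrho\log\tau}{t\,\tau^{4/3}}\Big),\qquad|\dot w|\lesssim\frac\varrho{t\tau}.
\end{equation}
Let $v=\tau^{\mu+\nu}(w-q^\infty\varrho)$, with components $v^\pm\in\mathcal F^\pm$. Then $v^+(S)=0$ and $v^-(S)=\xi'$. We add to \eqref{BS} the two conditions
\begin{equation}\label{BS2}
|v^+|\le1,\qquad|v^-|\le1,
\end{equation}
and we redefine $T^*$ accordingly. Since $Aq^\infty=\mu q^\infty$ and $\nu<\frac13$, \eqref{eqw} gives $t\tau\dot v=(\mu+\nu-A)v+o(1)$. Therefore
\begin{equation}\label{trans2}
\pm\frac d{dt}|v^\pm|^2>0\qquad\text{whenever }|v^\pm|=1.
\end{equation}

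\subsection{Parameters and energy estimates}
\begin{lemma}\label{le:close4}
On $[T^*,S]$, we have $|q-q^\infty\varrho|\lesssim\varrho\tau^{-\nu}$, $\|\ve\|=o(b)$ and $|c_k-c_k^\infty|\lesssim t^{-1/2}$.
\end{lemma}
\begin{proof}
The first bound follows from \eqref{eqw} and \eqref{BS2}. For the second, we rewrite the source terms of Lemma~\ref{le:H}(ii). Note that any term $O_*(t^{-4})$ is $o(b^2/t)$.

\textbf{Step 1.} The interaction term. Let $I_k=\int U_k^2\ep=O_*(t^{-1})$. We use \eqref{eqe}, \eqref{const} and $\int U_k^2\nabla U_k=0$, together with $\int U_k^2|M_j|\lesssim_*t^{-2}b$ for $j\ne k$. This gives
\[
3\dot I_k=3\int U_k^2(\eta+\ell_k\cdot\nabla\ep)-\frac{32\pi^2}{\gamma_k}\dot q_k+O_*(t^{-2}).
\]
On the $k$th core, $X=\eta+\ell_k\cdot\nabla\ep$. Outside it, $U_k^2$ is $O_*(t^{-2})$ in $L^2$. Moreover, $|\alpha_k|+t|\dot\alpha_k|\lesssim\varrho t^{-2}$. By Lemma~\ref{le:int}(ii),
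\begin{equation}\label{src1}
\int RX=\sum_k\Big(\frac d{dt}(3\alpha_kI_k)+\frac{32\pi^2}{\gamma_k}\alpha_k\dot q_k\Big)+O_*(t^{-4}).
\end{equation}

\textbf{Step 2.} The modulation term. Let $\Gamma_k=8|T_{\ell_k}(x-\ell_kt)|^{-2}$. Outside the $k$th core, $|\nabla^i(M_k-\dot q_k\Gamma_k)|\lesssim_*b|y_k|^{-3-i}$ for $i=0,1$. Hence
\begin{equation}\label{src2}
\cB_k(M_k)=\dot q_k\cB_k(\Gamma_k)+O_*(t^{-4}).
\end{equation}
An integration by parts gives $\cB_k(\Gamma_k)=\int(\eta g_1+\ep g_2)$, where
\[
g_1=(\bc-\ell_k)\cdot\nabla\Gamma_k+\chi_0\Gamma_k,\qquad g_2=\dv\big((\bc-\ell_k)\,\ell_k\cdot\nabla\Gamma_k\big)-\chi_0\,\ell_k\cdot\nabla\Gamma_k.
\]
These functions vanish on the $k$th core, and $|\nabla_{t,x}^ig_j|\lesssim(t+|x|)^{-2-j-i}$ by \eqref{symb}. So $|\cB_k(\Gamma_k)|\lesssim b/t$. By \eqref{eqe},
\begin{multline*}
\frac d{dt}\cB_k(\Gamma_k)=\int\eta(\partial_tg_1+g_2)+\int\ep(\Delta g_1+\partial_tg_2)+\int g_1(G+R)\\
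+\sum_j\int(g_1\,\ell_j\cdot\nabla M_j-g_2M_j).
\end{multline*}
We have $\|G\|_{L^{4/3}}\lesssim b$, $\|R\|_{L^2}\lesssim\varrho t^{-2}$, and $|\nabla^iM_j|\lesssim b|y_j|^{-2-i}$ for $i=0,1$. Thus the term containing $R$ is $O(\varrho t^{-3})$ and all the others are $O(bt^{-2})$. Consequently,
\begin{equation}\label{Theta}
\Theta_k=\frac{32\pi^2}{\gamma_k}\alpha_k-\cB_k(\Gamma_k)\qquad\text{satisfies}\qquad|\Theta_k|+t|\dot\Theta_k|\lesssim\varrho t^{-2}.
\end{equation}

\textbf{Step 3.} Bound on the energy norm. We write
\[
\dot q_k\Theta_k=\frac d{dt}\big((q_k-w_k)\Theta_k\big)-(q_k-w_k)\dot\Theta_k+\dot w_k\Theta_k.
\]
By \eqref{eqw} and \eqref{Theta},
\[
|q_k-w_k|\big(|\Theta_k|+t|\dot\Theta_k|\big)+t|\dot w_k\Theta_k|\lesssim\varrho^2t^{-2}\tau^{-\frac56}=b^2\tau^{-\frac16}.
\]
Hence the functional
\[
\tilde\cH=\cH-\sum_k\big(3\alpha_kI_k+(q_k-w_k)\Theta_k\big)
\]
equals $\cH+o(b^2)$. Since $b_0=o(b)$, Lemma~\ref{le:H}(ii), \eqref{src1} and \eqref{src2} give
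\[
-\frac d{dt}(t^\kappa\tilde\cH)\le o(t^{\kappa-1}b^2),\qquad\tilde\cH(S)=o(b(S)^2).
\]
As $\kappa<2$, the function $t^{1+\kappa/2}b^2$ is decreasing for large $t$. Integration on $[t,S]$ therefore yields $\tilde\cH\le o(b^2)$. By Lemma~\ref{le:H}(i), $\|\ve\|=o(b)$.

\textbf{Step 4.} Estimate on the centers. Let $e=\frac12((\partial_tu)^2+|\nabla u|^2)-F(u)$ and $\mathbf p=-\partial_tu\nabla u$. The densities $e$, $\mathbf p$ and $xe-t\mathbf p$ obey local conservation laws, and the flux of $e$ is $\mathbf p$. Set
\[
\Pi_k=\int\vartheta_k(\mathbf p-\ell_ke),\qquad\Xi_k=\int\vartheta_k(x-\ell_kt-c_k^\infty)e.
\]
On the support of $\nabla_{t,x}\vartheta_k$, the integral of $|\nabla_{t,x}u|^2+u^4$ is $O_*(t^{-2})$. Hence
\[
\dot\Pi_k=O_*(t^{-3}),\qquad\dot\Xi_k=\Pi_k+O_*(t^{-2}).
\]
For a traveling ground state of speed $\ell_k$, the density $e$ is even about the center, $\int\mathbf p=\ell_k\int e$, and $\int e=E_k:=\frac14\gamma_k\int W^4>0$. We expand $u$ around $U_k$ on the support of $\vartheta_k$. There, $\ve$ and the other solitons have energy norm $O_*(t^{-1})$, and $|\nabla^iU_j|\lesssim_*t^{-2-i}$ for $j\ne k$. Also, $\la y_k\ra\nabla U_k$ is $O_*(1)$ in $L^2$ on this set, and $\la y_k\ra U_k^3$ is $O_*(1)$ in $L^{4/3}$. We obtain
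\[
\Pi_k=O(\|\ve\|)+O_*(t^{-2}),\qquad\Xi_k=E_k(c_k-c_k^\infty)+O_*(t^{-1}).
\]
In particular, $\Pi_k(S)=O(S^{-3/2})$ and $\Xi_k(S)=O_*(S^{-1})$. Integrating twice from $S$ gives $|\Pi_k|\lesssim t^{-3/2}$ and then $|\Xi_k|\lesssim t^{-1/2}$. The bound on $c_k$ follows.
\end{proof}

\subsection{End of the proof of Proposition~\ref{pr:unif} for $d=4$}
Since $\nu>\frac14$, Lemma~\ref{le:close4} strictly improves \eqref{par} and the bound on $\ve$, for large $T_0$. As in \S\ref{s:end}, \eqref{trans} and \eqref{trans2} show that $|z^+|<b_0$ and $|v^+|<1$ on $[T^*,S]$.

Suppose that $T^*>T_0$ for every $(\xi,\xi')$ in the product $\mathbf B$ of the two closed unit balls. Then $(z^-/b_0,v^-)$ lies on $\partial\mathbf B$ at time $T^*$, and it leaves $\mathbf B$ transversally by \eqref{trans} and \eqref{trans2}. So $T^*$ is continuous on $\mathbf B$, and equals $S$ on $\partial\mathbf B$. The map
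\[
(\xi,\xi')\mapsto\Big(\frac{z^-(T^*)}{b_0(T^*)},\ v^-(T^*)\Big)
\]
is thus a continuous retraction of $\mathbf B$ onto $\partial\mathbf B$, which is impossible. Hence $T^*=T_0$ for some $(\xi,\xi')$. This proves Proposition~\ref{pr:unif} and Theorem~\ref{th:2}.

\begin{thebibliography}{99}
\bibitem{BC} A. Bulut, M. Czubak, D. Li, N. Pavlovi\'c and X. Zhang, Stability and unconditional uniqueness of solutions for energy critical wave equations in high dimensions, \emph{Comm. Partial Differential Equations} 38 (2013).
\bibitem{CM} R. C\^ote and Y. Martel, Multi-travelling waves for the nonlinear Klein--Gordon equation, \emph{Trans. Amer. Math. Soc.} 370 (2018).
\bibitem{CMM} R. C\^ote, Y. Martel and F. Merle, Construction of multi-soliton solutions for the $L^2$-supercritical gKdV and NLS equations, \emph{Rev. Mat. Iberoam.} 27 (2011).
\bibitem{dP} M. del Pino, M. Musso, F. Pacard and A. Pistoia, Large energy entire solutions for the Yamabe equation, \emph{J. Differential Equations} 251 (2011).
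\bibitem{Di} W. Ding, On a conformally invariant elliptic equation on $\R^n$, \emph{Comm. Math. Phys.} 107 (1986).
\bibitem{DJKM} T. Duyckaerts, H. Jia, C. Kenig and F. Merle, Soliton resolution along a sequence of times for the focusing energy critical wave equation, \emph{Geom. Funct. Anal.} 27 (2017).
\bibitem{DKM} T. Duyckaerts, C. Kenig and F. Merle, Solutions of the focusing nonradial critical wave equation with the compactness property, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} 15 (2016).
\bibitem{GJZ} J. Gu, J. Jendrej and L. Zhao, Construction of multi-bubble solutions for the energy-critical wave equation in dimension four, arXiv:2606.04449.
\bibitem{JL} J. Jendrej and A. Lawrie, Two-bubble dynamics for threshold solutions to the wave maps equation, \emph{Invent. Math.} 213 (2018).
\bibitem{JM} J. Jendrej and Y. Martel, Construction of multi-bubble solutions for the energy-critical wave equation in dimension 5, \emph{J. Math. Pures Appl.} 139 (2020).
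\bibitem{Ka} I. Kadar, Construction of multi-soliton solutions for the energy critical wave equation in dimension 3, arXiv:2409.05267.
\bibitem{KM} C. Kenig and F. Merle, Global well-posedness, scattering and blow-up for the energy-critical focusing non-linear wave equation, \emph{Acta Math.} 201 (2008).
\bibitem{Ma} Y. Martel, Asymptotic $N$-soliton-like solutions of the subcritical and critical generalized Korteweg--de Vries equations, \emph{Amer. J. Math.} 127 (2005).
\bibitem{MM16} Y. Martel and F. Merle, Construction of multi-solitons for the energy-critical wave equation in dimension 5, \emph{Arch. Ration. Mech. Anal.} 222 (2016).
\bibitem{MM18} Y. Martel and F. Merle, Inelasticity of soliton collisions for the 5D energy critical wave equation, \emph{Invent. Math.} 214 (2018).
\bibitem{MM25} Y. Martel and F. Merle, Existence of multi-solitons with any parameters for the 5D energy critical wave equation, arXiv:2510.19609.
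\bibitem{MM26} Y. Martel and F. Merle, Classification of multi-solitons in one sense of time for the 5D energy-critical wave equation, arXiv:2609.09967.
\bibitem{Me} F. Merle, Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity, \emph{Comm. Math. Phys.} 129 (1990).
\bibitem{Mo} C. Morawetz, Time decay for the nonlinear Klein--Gordon equation, \emph{Proc. Roy. Soc. London Ser. A} 306 (1968).
\bibitem{MW} M. Musso and J. Wei, Nondegeneracy of nonradial nodal solutions to Yamabe problem, arXiv:1406.5938.
\bibitem{Re} O. Rey, The role of the Green's function in a nonlinear elliptic equation involving the critical Sobolev exponent, \emph{J. Funct. Anal.} 89 (1990).
\bibitem{Ro} C. Rodriguez, Threshold dynamics for corotational wave maps, \emph{Anal. PDE} 14 (2021).
\bibitem{Tr} N. Trudinger, Remarks concerning the conformal deformation of Riemannian structures on compact manifolds, \emph{Ann. Scuola Norm. Sup. Pisa} 22 (1968).
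\bibitem{Y19} X. Yuan, On multi-solitons for the energy-critical wave equation in dimension 5, arXiv:1809.05414.
\bibitem{Y21} X. Yuan, Construction of excited multi-solitons for the 5D energy-critical wave equation, arXiv:2005.11496.
\bibitem{Y22} X. Yuan, Construction of excited multi-solitons for the focusing 4D cubic wave equation, arXiv:2103.04168.
\end{thebibliography}
\end{document}
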